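\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{prf}[1]{\par\smallskip\noindent{\bf Proof of {#1}.}}{\hfill\qed\par\medskip}

\newcommand{\re}{\mathbb{R}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pt}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\gm}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\del}{\delta}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\rn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Chern-Simons-Dirac system with white noise data]
{Global well-posedness and mixing for one dimensional
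Chern-Simons-Dirac system with white noise data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Chern-Simons-Dirac system in $1+1$ dimensions is solved globally in time
for white noise data, which are rougher than the critical space $H^{-1/2}$.
Both null couplings, every mass and every size of the noise are allowed.
White noise is invariant modulo gauge, and the law of the solution is
Poincar\'e invariant. The flow is mixing of all orders, and correlations of
local fields are $O(|t|^{-1/2})$. After a gauge transformation the results
apply to the massive Thirring model. The main step is an identity between two
Girsanov densities, obtained by solving the system in the spatial direction.
\end{abstract}
\maketitle

\section{Chern-Simons-Dirac equation with white noise data}

This paper is about the Cauchy problem
\begin{equation}\label{CSD}
\left\{
\begin{aligned}
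 &i\gm^0(\pt_t-iA_0)\psi+i\gm^1(\pt_x-iA_1)\psi=m\psi,\\
 &\pt_tA_1-\pt_xA_0=\psi^*\al\psi,\\
 &\pt_tA_0-\pt_xA_1=0,\\
 &\psi(0)=\psi_0,\qquad \A(0)=0,
\end{aligned}
\right.
\end{equation}
for a spinor $\psi={}^t(\psi_1,\psi_2):\re^{1+1}\to\co^2$ and a real potential
$\A=(A_0,A_1)$. Here $m\ge0$,
\[
\gm^0=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\gm^1=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\]
and $\al$ is one of the null couplings $\gm^0$ and $-i\gm^1$. The condition
$\A(0)=0$ is only a choice of gauge.

The scaling critical spaces for \eqref{CSD} are $\dot H^{-1/2}$ and $L^1$.
Bournaveas-Candy-Machihara \cite{BCM} proved local well-posedness in $H^s$ for
$s>-1/2$, and global existence for finite charge. Machihara-Ogawa \cite{MO}
obtained global solutions in $L^p$ for all $1\le p\le\infty$, using ideas of
Delgado \cite{D} and Candy \cite{C}. They pointed out that the critical Sobolev
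regularity was open, both locally and globally. Machihara-Okamoto
\cite{MOk1,MOk2} showed that the standard Sobolev theory cannot be continued to
$s\le-1/2$. This leaves the question whether the system has global dynamics for
typical data at that regularity, and how those solutions behave for large time.

We answer this question for white noise, the Gaussian measure associated with
the charge. Fix $\nu>0$, and let $\xi={}^t(\xi_1,\xi_2)$ be the complex white noise with
\[
\E\,\xi_j(x)\overline{\xi_k(y)}=\tfrac{\nu}{2}\,\del_{jk}\del(x-y),\qquad
\E\,\xi_j(x)\xi_k(y)=0 .
\]
Almost surely, $\xi\in H^s_{\rm loc}$ if and only if $s<-1/2$. Take a real
$\rho\in C_c^\infty(\re)$ with integral one, and put
$\rho_\ep=\ep^{-1}\rho(\cdot/\ep)$. Let $(\psi^\ep,\A^\ep)$ be the smooth global
solution of \eqref{CSD} with $\psi_0=\rho_\ep*\xi$. Up to a constant phase, its
gauge invariant state at time $t$ is
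\[
\Psi^\ep(t,x)=\exp\Big(-i\int_0^xA_1^\ep(t,y)\,dy\Big)\psi^\ep(t,x).
\]

\begin{thm}[global well-posedness]\label{thm;gwp}
Let $\al=\gm^0$ or $-i\gm^1$, $m\ge0$ and $\nu>0$. Almost surely, as $\ep\to0$,
\[
(\psi^\ep,\A^\ep,\Psi^\ep)\to(\psi,\A,\Psi)\quad\text{in }
C([-T,T];H^s_{\rm loc}(\re))
\]
for all $T>0$ and $s<-1/2$. The limit does not depend on $\rho$. The nonlinear
terms of \eqref{CSD} converge as space-time distributions, without renormalization.
\end{thm}

We write $S_t\xi=\Psi(t)$.

\begin{thm}[invariance]\label{thm;inv}
For each $t\in\re$, $S_t\xi$ has the same law as $\xi$. For each $t,t'$ we have
$S_{t+t'}\xi=S_tS_{t'}\xi$ almost surely, up to a constant phase. Modulo gauge,
the law of the solution is invariant under space-time translations and Lorentz boosts.
\end{thm}

The last assertion is made precise in Proposition \ref{prop;poincare}.

Let $\cH$ be the space of square integrable functions of $\xi$ which are unchanged
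by $\xi\mapsto e^{i\theta}\xi$, $\theta\in\re$. We shall see that
\[
w=\lim_{\ep\to0}\big((\psi^\ep)^*\gm^0\psi^\ep+i(\psi^\ep)^*(-i\gm^1)\psi^\ep\big)
\]
exists as a space-time distribution. A \emph{local field} is a polynomial in
finitely many variables $\langle w,\chi\rangle$, $\chi\in C_c^\infty(\re^2)$, and
their conjugates. We write $O^{t,x}$ for the local field obtained from $O$ by
translating all test functions by $(t,x)$.

\begin{thm}[mixing and decay]\label{thm;mix}
\begin{enumerate}
\item If $O_1,\dots,O_k\in\cH$ are bounded, then
\[
\E\prod_{j=1}^kO_j(S_{t_j}\xi)\to\prod_{j=1}^k\E\,O_j
\quad\text{as }\min_{i\ne j}|t_i-t_j|\to\infty .
\]
\item Local fields have finite moments of all orders. For any two of them,
\[
|\Cov(O_1,O_2^{t,x})|\le C\big(1+\big||t|-|x|\big|\big)^{-1/2}.
\]
\item For every $f\in L^2(\re;\co^2)$, Theorem \ref{thm;gwp} also holds for the data
$f+\xi$, and $\E\,O(S_t(f+\xi))\to\E\,O(\xi)$ as $|t|\to\infty$ for all $O\in\cH$.
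\end{enumerate}
\end{thm}

By (3), arbitrarily large data of finite charge relax to equilibrium once an
arbitrarily weak white noise is added at time zero. There is no forcing or damping
at later times.

The same proof covers the massive Thirring model
\begin{equation}\label{MTM}
(\pt_t+\pt_x)u=-imv+ig|v|^2u,\qquad(\pt_t-\pt_x)v=-imu+ig|u|^2v,
\end{equation}
where $g\in\re$. This model is globally well-posed in its critical space $L^2$
\cite{C}, and ill-posed in $L^p$ for $p<2$ \cite{ST}. Put
\[
\mathcal G(u,v)=\exp\Big(\frac{ig}2\int_0^x(|u|^2-|v|^2)\,dy\Big)(u,v).
\]
This is a bijection on smooth pairs.

\begin{cor}[the Thirring model]\label{cor;MTM}
Let $(u^\ep,v^\ep)$ solve \eqref{MTM} with
$\mathcal G(u^\ep,v^\ep)|_{t=0}=\rho_\ep*\xi$. Up to a phase independent of $x$,
$\mathcal G(u^\ep,v^\ep)$ converges almost surely in the topology of Theorem
\ref{thm;gwp}. The limit satisfies Theorems \ref{thm;inv} and \ref{thm;mix},
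with $w=\lim u^\ep\overline{v^\ep}$.
\end{cor}

In fact, for $m>0$ the system \eqref{CSD} with $\al=-i\gm^1$ is gauge equivalent to
\eqref{MTM} with $g=1/(2m)$, which is integrable \cite{Mi}. We do not use
integrability, and we know of none for $\al=\gm^0$, $m>0$.

The closest earlier works concern wave maps. For $m=0$, \eqref{CSD} is the equation
of wave maps into $S^2$, written in a moving frame.
Bringmann-L\"uhrmann-Staffilani \cite{BLS} proved local well-posedness of wave maps
with Brownian data. Bringmann \cite{Br} proved global well-posedness and invariance
when the target is a compact Lie group. For spheres, Brze\'zniak-Jendrej \cite{BJ}
obtained a random field as an accumulation point of a measure preserving scheme on
a null lattice. For Dirac equations, de Suzzoni-Mal\'ez\'e \cite{dSM} constructed
a Gibbs measure for a zonal model on the sphere. White noise on the line is
invariant for KdV by Killip-Murphy-Vi\c{s}an \cite{KMV}, and that flow was recently
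shown to be mixing \cite{KdV}. We know of no earlier result on invariance of white
noise, or on mixing, for \eqref{CSD} or \eqref{MTM}.

Several tools are borrowed. The local theory uses the controlled paths of Gubinelli
\cite{Gu} in two variables. Jointly controlled paths appear in \cite{GH,CP}, and
are applied to two-parameter equations for signature kernels in \cite{CCIT}. We
pass from small rectangles to large ones by the argument of Bourgain \cite{Bo}, on
a null lattice as in \cite{BJ}. The decay estimate is a version, for observables,
of Klainerman's Sobolev inequality on hyperbolas \cite{K}. Multiple mixing follows
the shearing idea of Mozes \cite{Mz}.

The central new step is Proposition \ref{prop;girsanov}. The map from the past
boundary of a null rectangle to its future boundary involves an anticipating phase.
We therefore solve the system from the left corner of the rectangle. Both boundaries
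are then adapted transformations of the same data. We compute the two Girsanov
densities, and they are equal.

\vskip3mm\noindent
{\bf Remark.} Theorem \ref{thm;gwp} is an almost sure statement, and does not give
a solution for every element of $H^{-1/2}$. The exponent $1/2$ in Theorem
\ref{thm;mix} is that of the linear dispersive estimate. We do not claim that it is
optimal for gauge invariant fields.
\vskip3mm

The sections are arranged as follows. Section 2 turns the system into gauge
invariant integral equations, and Section 3 solves them for small rough data.
Section 4 proves invariance in one rectangle. Section 5 constructs the global
solution. Section 6 treats Poincar\'e invariance and the behavior for large time.

\section{Gauge invariant integral equations}

Put $u=\psi_1+\psi_2$, $v=\psi_1-\psi_2$, $a=x-t$ and $b=x+t$. Write
\[
A=A_0\,dt+A_1\,dx=A_a\,da+A_b\,db,\qquad D_a=\pt_a-iA_a,\quad D_b=\pt_b-iA_b .
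\]
Since $u\bar v=\psi^*\gm^0\psi+i\psi^*(-i\gm^1)\psi$, the first two equations of
\eqref{CSD} become
\begin{equation}\label{sys}
D_bu=\mu v,\qquad D_av=\bar\mu u,\qquad\pt_aA_b-\pt_bA_a=\RE(\kappa u\bar v).
\end{equation}
Here $\mu=-im/2$, while $\kappa=-1/2$ for $\al=\gm^0$ and $\kappa=i/2$ for
$\al=-i\gm^1$. The third equation is the Lorenz condition $\pt_aA_b+\pt_bA_a=0$.
From now on $\mu,\kappa\in\co$ are arbitrary. The system \eqref{sys} is gauge
invariant, and keeps its form under the exchange
\begin{equation}\label{swap}
(a,u,\mu,\kappa)\longleftrightarrow(b,v,\bar\mu,-\bar\kappa).
\end{equation}

A \emph{rectangle} is a set $[a_0,a_1]\times[b_0,b_1]$. Its \emph{left} and
\emph{right corners} are $(a_0,b_0)$ and $(a_1,b_1)$. They are joined by the
\emph{lower boundary}, through $(a_1,b_0)$, by the \emph{upper boundary}, through
$(a_0,b_1)$, and by the \emph{diagonal}. A \emph{path} is a continuous piecewise
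affine map $\ell=(a,b):[0,1]\to\re^2$. It is \emph{achronal} if $a$ and $b$ are
nondecreasing. It is a \emph{staircase} if, in addition, each piece is parallel to an axis.

A solution of \eqref{sys} is \emph{regular} if it is smooth on each closed cell of a
finite rectangular grid, $(u,A_a)$ is continuous across the lines $b=$ const, and
$(v,A_b)$ is continuous across the lines $a=$ const. The forms $u\,da$, $v\,db$ and
$A$ can then be integrated along any path. The \emph{trace} of the solution on
$\ell$ is
\begin{equation}\label{trace}
Z^\ell(\sigma)=\Big(\int_0^\sigma e^{-i\theta}u\,da,\
\int_0^\sigma e^{-i\theta}v\,db,\ a(\sigma),\ b(\sigma)\Big),
\qquad\theta(\sigma)=\int_0^\sigma A,
\end{equation}
where all integrals are along $\ell$. Only increments of $Z^\ell$ matter, and we omit
constant components. A gauge transformation multiplies the first two components by
one constant phase. We call this a \emph{rotation} of the trace.

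A piecewise smooth trace may be prescribed freely on two adjacent edges of a
rectangle, on its diagonal, or on a staircase from the left to the right corner. It
comes from a regular solution in the whole rectangle, unique up to gauge. Indeed, in
the Lorenz gauge \eqref{sys} is a semilinear transport system. As in \cite{D,MO}, the
inequalities $|\pt_b|u||\le|\mu||v|$ and $|\pt_a|v||\le|\mu||u|$ give a priori bounds,
whichever corner one starts from. In particular $(\psi^\ep,\A^\ep)$ exists globally.

Let $a(r)$ and $b(s)$ be piecewise affine on $[0,1]$. We regard a regular solution
as a function of $(r,s)$, and distinguish two problems.
\begin{itemize}
\item[(C)] The initial curve is $\{s=0\}\cup\{r=0\}$. The traces on its two parts are
$X=(F,a)$ and $Y=(G,b)$. We put $r_*=s_*=0$.
\item[(D)] The initial curve is $\{r=s\}$. The trace on it is $X=Y=(F,G,a,b)$. We put
$r_*=s$ and $s_*=r$.
\end{itemize}
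Let $\theta_1(r,s)$ be the integral of $A$ from $(0,0)$ to $(r_*,s)$ along the initial
curve, and from there to $(r,s)$ with $s$ fixed. Define $\theta_2(r,s)$ in the same
way, passing through $(r,s_*)$. Set
\[
U=\int_{r_*}^re^{-i\theta_1}u\,da,\qquad V=\int_{s_*}^se^{-i\theta_2}v\,db,\qquad
M=\int_{r_*}^r\bar U\,dU,
\]
\[
I=\int_{s_*}^s\Big(\int_{r_*}^ru\bar v\,da\Big)db,\qquad\Phi=\theta_2-\theta_1 .
\]

\begin{lem}\label{lem;integral}
In both cases $\Phi=\RE(\kappa I)$, and
\begin{equation}\label{int}
\begin{aligned}
U&=\int_{r_*}^re^{i\Phi}(dF+\mu V\,da),&
M&=\int_{r_*}^r\bar Ue^{i\Phi}(dF+\mu V\,da),\\
V&=\int_{s_*}^se^{-i\Phi}(dG+\bar\mu U\,db),&
I&=\int_{s_*}^s(U\,d\bar G+\mu M\,db).
\end{aligned}
\end{equation}
Here $F=F(r)$ and $G=G(s)$. Moreover,
\begin{equation}\label{forms}
\begin{gathered}
u\,da=e^{i(\theta_1+\Phi)}(dF+\mu V\,da),\qquad
v\,db=e^{i\theta_1}(dG+\bar\mu U\,db),\\
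A=d\theta_1+\RE\big(\kappa U\,d\bar G+\kappa\mu M\,db\big).
\end{gathered}
\end{equation}
\end{lem}

\begin{prf}{Lemma \ref{lem;integral}}
The first equation of \eqref{sys} says that
$\pt_s(e^{-i\theta_2}u\dot a)=\mu\dot a\,\pt_sV$. At $s=s_*$ we have
$e^{-i\theta_2}u\dot a=\dot F$ and $V=0$. This gives the formula for $u\,da$, and the
one for $v\,db$ is obtained in the same way. The last equation of \eqref{sys} gives
\[
\pt_s\Phi=\dot b\int_{r_*}^r(\pt_aA_b-\pt_bA_a)\,da=\RE(\kappa\,\pt_sI),
\]
and $\Phi=I=0$ at $s=s_*$. Next,
\[
\pt_sI=\int_{r_*}^r\overline{(\dot G+\bar\mu U\dot b)}\,dU
=U\dot{\bar G}+\mu M\dot b .
\]
This proves \eqref{int}. Finally $\pt_r\theta_1=A_a\dot a$ and
$\pt_s\theta_2=A_b\dot b$, so that $A-d\theta_1=\pt_s\Phi\,ds$.
\end{prf}

\section{Bilinear estimate and local well-posedness}

Fix $1/3<\beta<1/2$. We first recall what we need from \cite[Chapter 4 and Section
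7.1]{FH}. A piecewise smooth $X:[0,1]\to\re^d$ is always considered together with its
iterated integrals $\mathbb X_{rr'}=\int_r^{r'}X_{r\sigma}\otimes dX_\sigma$, where
$X_{r\sigma}=X_\sigma-X_r$. Put $[R]_\gm=\sup|R_{rr'}|/|r'-r|^\gm$ and
\[
\rn X=[X]_\beta+[\mathbb X]_{2\beta}^{1/2},\qquad
d(X,\tilde X)=[X-\tilde X]_\beta+[\mathbb X-\tilde{\mathbb X}]_{2\beta}.
\]
Geometric rough paths are the elements of the completion for $d$. A \emph{rough
trace} on $\ell$ is a limit, for $d$, of traces on $\ell$ of regular solutions.

For a Banach space $E$, the space $\cD_X(E)$ of controlled paths consists of the
pairs $(f,f')$ for which
\[
\|f\|=\max\big\{\|f\|_\infty,\|f'\|_\infty,[f']_\beta,[R^f]_{2\beta}\big\}<\infty,
\qquad R^f_{rr'}=f_{rr'}-f'_rX_{rr'} .
\]
Here $f$ and the components of $f'$ take values in $E$, and we take the maximum over
components. Suppose $\rn X\le1$. The rough integral satisfies
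\begin{equation}\label{sewing}
\Big|\int_r^{r'}f\,dX^j-f_rX^j_{rr'}-f'_r\mathbb X^{\cdot j}_{rr'}\Big|
\le C\|f\|\,|r'-r|^{3\beta},
\end{equation}
and is a bounded operator on $\cD_X(E)$. It is jointly continuous in $(X,f)$, where
paths controlled by different $X$ are compared through $f$, $f'$ and $R^f$. It is the
usual integral if $X$ is piecewise smooth. The analogous statements hold for the
integral of one controlled path against another. In particular a controlled path is
itself a rough path, which depends continuously on $(X,f)$.

For functions of $(r,s)$ we use the space
\[
\cE=\cD_X(\cD_Y(\co))=\cD_Y(\cD_X(\co)).
\]
Its elements consist of a function $f$ and three derivatives $f^1,f^2,f^{12}$. The two
descriptions agree, because both norms are the supremum of the same numbers. These
are obtained by applying an evaluation or a difference quotient from the norm of
$\cD_X$ in $r$, and one from the norm of $\cD_Y$ in $s$. Elements over different
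$(X,Y)$ are compared through the same numbers.

\begin{lem}\label{lem;bilinear}
Let $\rn X,\rn Y\le1$. Then $\|f\tilde f\|_\cE\le C\|f\|_\cE\|\tilde f\|_\cE$. In both
cases {\rm(C)} and {\rm(D)},
\[
\Big\|\int_{r_*}^rf\,dX^j\Big\|_\cE+\Big\|\int_{s_*}^sf\,dY^j\Big\|_\cE\le C\|f\|_\cE .
\]
These operations are continuous also with respect to $(X,Y)$.
\end{lem}

\begin{prf}{Lemma \ref{lem;bilinear}}
If $E$ is a commutative Banach algebra, then so is $\cD_X(E)$, up to a constant in the
norm. Indeed,
\[
(f\tilde f)'=f'\tilde f+f\tilde f',\qquad
R^{f\tilde f}_{rr'}=R^f_{rr'}\tilde f_r+f_rR^{\tilde f}_{rr'}+f_{rr'}\tilde f_{rr'} .
\]
Using this twice gives the product estimate and its continuity.

In case (C), the first integral is the rough integral with $E=\cD_Y(\co)$. For its
continuity, regard all the spaces $\cD_Y(\co)$ as subspaces of one space $\ell^\infty$,
through the numbers defining their norms. The second integral is symmetric to the first.

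In case (D) we have $\int_s^rf\,dX^j=J(r,s)-J(s,s)$, where $J=\int_0^rf\,dX^j\in\cE$.
A controlled function of one variable belongs to $\cE$. So it suffices to show that
$s\mapsto J(s,s)$ is controlled. Since $X=Y$,
\[
J(s',s')-J(s,s)=\big(J^1(s,s)+J^2(s',s)\big)X_{ss'}
+R^{J(\cdot,s)}_{ss'}+R^{J(s',\cdot)}_{ss'} .
\]
The functions $J^1$ and $J^2$ are $\beta$-H\"older in both variables. Hence $J(s,s)$
is controlled, with derivative $(J^1+J^2)(s,s)$ and norm at most $C\|J\|_\cE$. The same
formula gives continuity.
\end{prf}

\begin{prop}\label{prop;local}
There is $\del_0>0$ with the following property. If $\rn X,\rn Y\le\del\le2\del_0$,
then the Picard iteration for \eqref{int} converges in $\cE^4$, in both cases {\rm(C)}
and {\rm(D)}. The limit depends continuously on $(X,Y)$, and
\[
\|I\|_\infty+\sup_s\rn{(U(\cdot,s),a)}+\sup_r\rn{(V(r,\cdot),b)}\le C\del .
\]
For the trace of a regular solution, the limit consists of the functions of Lemma
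\ref{lem;integral}.
\end{prop}

\begin{prf}{Proposition \ref{prop;local}}
Use the space $\cE$ over $X/\del$ and $Y/\del$. By Lemma \ref{lem;bilinear}, every
integral in \eqref{int} is then an operator of norm at most $C\del$. The integrands are
everywhere convergent power series in the unknowns and their conjugates. For small
$\del$, the right hand side is therefore a contraction of the unit ball of $\cE^4$, and
its fixed point has norm at most $C\del$. This gives the bounds.

The iterates starting from zero do not depend on the normalization by $\del$. Each of
them is continuous in $(X,Y)$, and they converge uniformly for
$\rn X,\rn Y\le2\del_0$. So the limit is continuous. For piecewise smooth $X$ and $Y$,
\eqref{int} is a classical Volterra system. It has only one continuous solution by
Gronwall's inequality, and this proves the last assertion.
\end{prf}

Parametrize each edge of a rectangle, and its diagonal, by $[0,1]$. A trace on such
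segments is \emph{$\del$-small} if its norm $\rn\cdot$ is less than $\del$ on each of
them. Rotation and reversal of the parameter do not change this norm.

Suppose that the trace is $\del$-small on two adjacent edges, or on the diagonal, with
$\del\le2\del_0$. The traces on all four edges are given by $U$ and $V$, up to reversal
and rotation by values of $\pm\Phi$. They are therefore $C_0\del$-small, for some
$C_0\ge1$, and continuous in the data. We fix
\[
\del_1=\del_0/(2C_0).
\]
On $\del_1$-small rough traces we obtain four continuous maps. The map $R^+$ goes from
the lower to the upper boundary, and $R^-$ goes back. The maps $R_0^+$ and $R_0^-$ go
from the diagonal to the upper and to the lower boundary. All these traces start at
the left corner. The difference between the integrals of $A$ along the old and the new
path is a value of $\pm\Phi$, so it is continuous too. Relations between the small
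data problems which hold for regular solutions extend to rough traces by continuity.

\section{Invariance in one rectangle}

Let $B_\pm$ be the primitives of $\xi_1\pm\xi_2$. They are independent complex Brownian
motions, with $d\langle B_\pm,\bar B_\pm\rangle=\nu\,dx$ and
$\langle B_\pm,B_\pm\rangle=0$. Put $B^\ep_\pm=\rho_\ep*B_\pm$ and $B^0_\pm=B_\pm$. For
an achronal path $\ell=(a,b)$ let
\[
X^{\ell,\ep}=(B_+^\ep\circ a,\ B_-^\ep\circ b,\ a,\ b),
\]
with Stratonovich iterated integrals if $\ep=0$. We call a random rough trace on $\ell$
\emph{Brownian} if it has the law of $X^{\ell,0}$. Its restrictions to successive parts
of $\ell$ are independent, and the law of each is rotation invariant.

\begin{lem}\label{lem;gauss}
There is $\vartheta>0$ such that, for $q<\infty$, $\ep,\ep'\in[0,1]$ and achronal
paths $\ell,\ell'$,
\[
\|d(X^{\ell,\ep},X^{\ell',\ep'})\|_{L^q(\PP)}\le C\eta^\vartheta,\qquad
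\eta=\|\ell-\ell'\|_\infty+|\ep-\ep'| .
\]
The constant depends on the paths only through their Lipschitz constants.
\end{lem}

\begin{prf}{Lemma \ref{lem;gauss}}
Consider a parameter interval of length $k$. The increment of a real Brownian
component is the Wiener integral of the mollified indicator of an interval of length
$O(k)$. Two different real components are independent. Their iterated integral is the
double Wiener integral of the mollified indicator of a plane region, which is bounded
by two segments and a monotone arc. This region has area $O(k^2)$ and perimeter $O(k)$.

Mollification is an average of translations. Hence passing from $(\ell,\ep)$ to
$(\ell',\ep')$ changes the two kernels in $L^2$ by at most
\[
C\min(k,\eta)^{1/2}\le Ck^{1/2-\vartheta}\eta^\vartheta
\quad\text{and}\quad
Ck^{1/2}\min(k,\eta)^{1/2}\le Ck^{1-\vartheta}\eta^\vartheta .
\]
Iterated integrals involving $a$ or $b$ are obtained by integrating such an indicator
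in one or both variables, and satisfy the second bound as well. The iterated integral of
a component with itself is half the square of its increment. All moments are equivalent
on Wiener chaos of order at most two. For $\vartheta<1/2-\beta$, the claim now follows
from Kolmogorov's criterion for the rough path distance \cite[Theorem 3.3]{FH}.
\end{prf}

\begin{prop}[invariance in one rectangle]\label{prop;girsanov}
Let $Z^-$ and $Z^+$ be Brownian traces on the lower and the upper boundary of a
rectangle. For every Borel set $\mathcal B$,
\begin{equation}\label{dom}
\PP\big(Z^\mp\text{ is $\del_1$-small},\ R^\pm Z^\mp\in\mathcal B\big)
\le\PP(Z^\pm\in\mathcal B).
\end{equation}
\end{prop}

\begin{prf}{Proposition \ref{prop;girsanov}}
Let the rectangle be $[0,h_1]\times[0,h_2]$. We write all functions in the variables
$a,b$. Take independent Brownian traces $(F,a)$ on $\{b=0\}$ and $(G,b)$ on $\{a=0\}$.
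These edges meet at the left corner. Let $\Omega$ be the event that both traces are
$\del_0$-small. On $\Omega$ we solve (C) and put
\[
\tilde G=V(h_1,\cdot),\qquad\tilde F=U(\cdot,h_2).
\]
By the definition of $\theta_1$ and $\theta_2$, the trace on the lower boundary is
$(F,\tilde G)$, and the trace on the upper boundary is $(G,\tilde F)$.

\smallskip\noindent\emph{Step 1. The density for the lower boundary.}
Use the filtration generated by all of $F$ and by $G|_{[0,b]}$. Let $\tau=0$ if
$\rn{(F,a)}\ge\del_0$. Otherwise let $\tau$ be the first time at which the stopped path
$(G,b)$ has norm $\del_0$, or $h_2$ if there is no such time. This norm is continuous in
the time of stopping, being a uniform limit of the same quantities for smooth paths.
Solve (C) with the path stopped at $\tau$. The Picard iterates and their derivatives
are adapted, and so is the solution. For adapted controlled integrands, the rough
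integral against Brownian motion is the Stratonovich integral \cite[Section 5.2]{FH}.

In the rest of this step and the next, functions are evaluated at $a=h_1$ unless they
are integrated in $a$. For $b\le\tau$, \eqref{int} gives
\[
d\tilde G=e^{-i\Phi}\circ(dG+\bar\mu U\,db),\qquad
d\Phi=\tfrac\kappa2U\circ d\bar G+\tfrac{\bar\kappa}2\bar U\circ dG
+\RE(\kappa\mu M)\,db .
\]
Thus $d\langle\Phi,G\rangle=\frac12\nu\kappa U\,db$, and the It\^o form of the first
equation is
\[
d\tilde G=e^{-i\Phi}(dG+cU\,db),\qquad c=\bar\mu-\frac{i\nu\kappa}4 .
\]
Continue $\tilde G$ after $\tau$ by $d\tilde G=dG$. Up to time $\tau$, its Stratonovich
iterated integrals are those given by Proposition \ref{prop;local}. Since $U$ is bounded,
\[
Q=\exp\Big(-\frac2\nu\RE\int_0^\tau cU\,d\bar G
-\frac{|c|^2}\nu\int_0^\tau|U|^2\,db\Big)
\]
has conditional expectation one given $F$. By the theorems of Girsanov and L\'evy,
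$(F,\tilde G)$ is a Brownian trace under $Q\,\PP$.

\smallskip\noindent\emph{Step 2. Computation of the density.}
For a regular solution,
\[
\pt_b(e^{-i\theta_1}u)=i\,\pt_b\Phi\;e^{-i\theta_1}u+\mu(\dot G+\bar\mu U).
\]
Integrate this over $0\le a\le h_1$. We obtain
\[
dU=\Big(\frac{i\bar\kappa}2M+\mu h_1\Big)\circ dG
+\frac{i\kappa}4U^2\circ d\bar G+N\,db,
\]
where $N=\int_0^{h_1}\big(i\RE(\kappa\mu M)\,d_aU+|\mu|^2U\,da\big)$. We also have
$2\RE M=|U|^2$. Both identities extend to rough traces by Proposition \ref{prop;local}.
The first one gives
\[
d\langle U,\bar G\rangle=\nu\Big(\frac{i\bar\kappa}2M+\mu h_1\Big)db .
\]
Write $I_0=I(h_1,h_2)$. On $\Omega$ we have $\tau=h_2$, and the last equation of
\eqref{int} yields
\[
\int_0^{h_2}U\,d\bar G
=I_0-\mu\int_0^{h_2}M\,db-\frac12\langle U,\bar G\rangle_{h_2}
=I_0-\bar c\int_0^{h_2}M\,db-\frac\nu2\mu h_1h_2 .
\]
Insert this into $Q$. The terms containing $M$ and $|U|^2$ cancel, and we are left with
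\begin{equation}\label{density}
Q=\exp\Big(-\frac2\nu\RE(cI_0)+h_1h_2\RE(c\mu)\Big)\qquad\text{on }\Omega .
\end{equation}

\smallskip\noindent\emph{Step 3. The upper boundary.}
Apply Steps 1 and 2 after the exchange \eqref{swap}. This extends $\tilde F$ outside
$\Omega$, and gives a density $Q'$ under which $(G,\tilde F)$ is Brownian. The exchange
replaces $\mu$ by $\bar\mu$, $I_0$ by $\bar I_0$, and $c$ by
$\mu+i\nu\bar\kappa/4=\bar c$. The right hand side of \eqref{density} does not change.
Hence
\[
Q=Q'\qquad\text{on }\Omega .
\]

\smallskip\noindent\emph{Step 4. Conclusion.}
Suppose that $(F,\tilde G)$ is $\del_1$-small. Then the trace on the lower boundary of
$[0,h_1]\times[0,\tau]$ is $\del_1$-small, with the second edge parametrized by
stopping. So $(G,b)$ stopped at $\tau$ has norm at most $C_0\del_1<\del_0$. It follows
that $\Omega$ occurs, and that $R^+(F,\tilde G)=(G,\tilde F)$. The left hand side of
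\eqref{dom}, with the upper signs, is therefore at most
\[
\E\big[Q;\ \Omega,\ (G,\tilde F)\in\mathcal B\big]
\le\E\big[Q';\ (G,\tilde F)\in\mathcal B\big]=\PP(Z^+\in\mathcal B).
\]
The lower signs follow from \eqref{swap}.
\end{prf}

\section{Time global well-posedness}

\subsection{Solutions in a large rectangle}
For a rectangle $D'$ we put $I_{D'}=\iint_{D'}u\bar v\,da\,db$. This subsection proves
the following statement.

\begin{prop}\label{prop;global}
Let $D$ be a rectangle. Let $\ell_0$ be a staircase from its left to its right corner
or, if $D$ is a square, its diagonal. There are open sets $\Omega_n$ of rough traces on
$\ell_0$ such that $\PP(X^{\ell_0,0}\notin\Omega_n)=O(n^{-q})$ for every $q$, and such
that the following hold.
\begin{enumerate}
\item Suppose that the traces on $\ell_0$ of a sequence of regular solutions in $D$
converge to $Z\in\Omega_n$. Then their traces converge on each staircase in $D$
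starting at the left corner, and $I_{D'}$ converges uniformly for $D'\subset D$. The
limits depend only on $Z$, continuously, and $|I_{D'}|\le Cn^2$ in the limit.
\item If $Z$ is Brownian, then the limiting trace on each such staircase is Brownian.
\end{enumerate}
\end{prop}

\begin{prf}{Proposition \ref{prop;global}}
Divide $D$ into $O(n^2)$ cells with sides at most $1/n$, so that $\ell_0$ consists of
edges or of diagonals of cells. Consider a path which crosses a cell along its lower
boundary, its upper boundary or its diagonal. A \emph{move} replaces this part by the
upper or the lower boundary. The move is \emph{admissible} if the trace on the replaced
part is $\del_1$-small. Split the trace into the pieces before, in and after the cell.
An admissible move acts by
\begin{equation}\label{move}
(Z_1,Z_2,Z_3)\mapsto(Z_1,\ RZ_2,\ e^{i\phi(Z_2)}Z_3).
\end{equation}
Here $R$ is one of $R^\pm,R_0^\pm$, and $-\phi$ is the change in the integral of $A$.

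Fix one sequence of moves from $\ell_0$ up to the upper boundary of $D$, and one from
$\ell_0$ down to the lower boundary. Let $\Omega_n$ be the set of traces for which all
these moves are admissible. It is open, because \eqref{move} is continuous. In the
situation of (1), induction shows that the traces on all edges of the grid converge to
$\del_0$-small limits. We can thus apply Proposition \ref{prop;local} in every cell. It
gives convergence of $I_{D'}$, with the stated bound. It also gives convergence of the
traces on all segments parallel to the axes. The rotations needed to join such segments
are determined by integrals of $\RE(\kappa u\bar v)$ over rectangles. This proves (1).

\smallskip\noindent\emph{The case of a staircase.}
Say that a measure on traces is \emph{dominated} if it is at most the Brownian law.
Under the Brownian law, $Z_1,Z_2,Z_3$ are independent and $Z_3$ is rotation invariant.
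By Proposition \ref{prop;girsanov}, a dominated measure therefore stays dominated when
we restrict it to the set where a move is admissible and then apply \eqref{move}.

By scaling, the norm of a Brownian trace on an edge or a diagonal of a cell is
$O(n^{-1/2})$ in every $L^q(\PP)$. So the probability that a given move is the first
inadmissible one is $O(n^{-q})$ for every $q$. Summing over the $O(n^2)$ moves proves
the estimate for $\Omega_n$.

To prove (2), extend the given staircase to the right corner, and choose the grid so
that it contains this staircase. It is reached from $\ell_0$ by $O(n^2)$ moves. Hence
the law of its limiting trace, restricted to an event of probability $1-O(n^{-q})$, is
dominated. Letting $n\to\infty$, we find that the law itself is dominated. Since it is
a probability measure, it is the Brownian law.

\smallskip\noindent\emph{The case of the diagonal.}
The same argument applies once we know \eqref{dom} for $R_0^\pm$. Let $\ell$ be the
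diagonal of a cell, and let $\ell_N$ be an inscribed staircase with $N$ equal steps,
parametrized with constant speed. By the case just treated, $X^{\ell_N,0}$ determines a
Brownian trace $Z_N^+$ on the upper boundary of the cell.

If $\rn{X^{\ell_N,0}}<\del_0$, we can also solve (D) along $\ell_N$. The result is
$Z_N^+$, reparametrized by the components of $\ell_N$, because both are limits for the
same regular solutions. These reparametrizations tend uniformly to the identity. By
Lemma \ref{lem;gauss}, $X^{\ell_N,0}\to X^{\ell,0}$ in probability. Consider the event
that $X^{\ell,0}$ is $\del_1$-small. On it, Proposition \ref{prop;local} shows that
$Z_N^+$ and its iterated integrals converge uniformly, in probability, to those of
$R_0^+X^{\ell,0}$. Test with bounded nonnegative functions which are continuous for
this convergence. This gives \eqref{dom} for $R_0^+$, and $R_0^-$ is treated in the same way.
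\end{prf}

\subsection{Convergence at fixed times}
We now return to $(\psi^\ep,\A^\ep)$. Let $D=[-L,L]^2$, whose diagonal $\ell_0$ lies in
$\{t=0\}$. The trace on $\ell_0$ is $X^{\ell_0,\ep}$. Let $\varphi$ solve
$\pt_a\pt_b\varphi=\RE(\kappa u\bar v)$ with zero Cauchy data at $t=0$. The Lorenz
condition and $\A(0)=0$ give
\begin{equation}\label{lorenz}
A=\tfrac12(\pt_b\varphi\,db-\pt_a\varphi\,da),\qquad A_0=\tfrac12\pt_x\varphi .
\end{equation}

\begin{prf}{Theorem \ref{thm;gwp}}
For $|t|\le L/2$, let $\ell(t)$ be the segment $|x|\le L/2$ at time $t$. By Lemma
\ref{lem;gauss} and Kolmogorov's theorem, we may assume that $X^{\ell_0,\ep}$ and
$X^{\ell(t),\ep}$ are continuous in $(t,\ep)$, up to $\ep=0$. Almost surely
$X^{\ell_0,0}\in\Omega_n$ for some $n$. Fix such a sample and the corresponding grid.

Call a family $f^\ep$ of functions on a cell, or on an edge, \emph{tame} if there are
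functions $f^\ep_\pm$, with values in the real linear maps on $\co$, with two
properties. First, $f^\ep$ and $f^\ep_\pm$ are bounded in $C^\beta$ and converge
uniformly as $\ep\to0$. Second, for $p=(a,b)$ and $p'=(a',b')$,
\[
\big|f^\ep(p')-f^\ep(p)-f_+^\ep(p)(B_+^\ep)_{aa'}-f_-^\ep(p)(B_-^\ep)_{bb'}\big|
\le C|p-p'|^{2\beta}.
\]
The coordinates $a,b$ are tame, and so are smooth functions of tame families.

We claim that the traces and $\varphi$ are tame on all edges. Consider first a cell on
$\ell_0$, and apply (D), in which $\Phi=\varphi$. On the edges $a=$ const, the functions
$V$ and $I$ are integrals against $dB_-^\ep$ and $db$ only. They are tame by
\eqref{sewing} and Proposition \ref{prop;local}. The edges $b=$ const follow from
\eqref{swap}.

Next suppose that the claim holds on two adjacent edges of a cell, meeting at
$(a_0,b_0)$, and apply (C). The functions $U,V,M,I$ converge in $\cE$. Substituting the
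expansions of the two traces into their expansions, we see that they are tame on the
cell. So are
\begin{align*}
\varphi(a,b)&=\Phi(a,b)+\varphi(a,b_0)+\varphi(a_0,b)-\varphi(a_0,b_0),\\
\theta_1(a,b)&=\varphi(a_0,b)-\tfrac12\varphi(a,b)-\tfrac12\varphi(a_0,b_0).
\end{align*}
The claim follows by induction. By \eqref{forms}, we have also shown that in every cell
each of the forms $u\,da$, $v\,db$, $A$, $d\varphi$ is a finite sum of terms
$f\,d\tilde f$ with $f,\tilde f$ tame.

Let $\ell$ be an achronal path. On the part of $\ell$ in one cell, a tame family is
controlled by $X^{\ell,\ep}$, with a bound which depends on $\ell$ only through its
Lipschitz constant. Hence the primitive of $f\,d\tilde f$ along $\ell$ is again
controlled. It differs from its compensated Riemann sums by
$O(\text{mesh}^{3\beta-1})$, uniformly as long as $X^{\ell,\ep}$ is bounded. These sums
are continuous functions of $(\ell,\ep,X^{\ell,\ep})$, up to $\ep=0$. So the primitive
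has the same continuity in the uniform norm. The argument can be repeated for the
further integrals in \eqref{trace}, and for the iterated integrals of $Z^\ell$. By
interpolation, the continuity holds in the H\"older and rough path metrics of any
exponent below $\beta$. This loss is harmless, since $\beta<1/2$ is arbitrary.

For $\ell=\ell(t)$, the Riemann sums converge uniformly in $t$ and in the end points of
the part considered. Along $\ell(t)$ the four forms above are $u\,dx$, $v\,dx$,
$A_1\,dx$ and $2A_0\,dx$, by \eqref{lorenz}. Adding the finitely many parts, we find
that the primitives in $x$ of $\psi^\ep$, $\A^\ep$ and $\Psi^\ep$ converge in
$C^{\beta'}([-L/2,L/2])$ for every $\beta'<1/2$, uniformly for $|t|\le L/2$. As $L$ is
arbitrary, this gives the asserted convergence. The limits are expressed through the
Stratonovich rough paths alone, so they do not depend on $\rho$.

Finally, $u\bar v=\pt_a\pt_bI_{[-L,a]\times[-L,b]}$ converges as a distribution by
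Proposition \ref{prop;global}. This defines $w$. The remaining nonlinear terms are
$iA_bu=\pt_bu-\mu v$ and $iA_av=\pt_av-\bar\mu u$, and they converge too.
\end{prf}

\subsection{Invariance of white noise}

\begin{prop}\label{prop;achronal}
Let $\ell$ be an achronal path in $D$ starting at the left corner. The trace of
$(\psi^\ep,\A^\ep)$ on $\ell$ converges almost surely to a Brownian trace $Z^\ell$.
Moreover, $S_t\xi$ has the law of $\xi$.
\end{prop}

\begin{prf}{Proposition \ref{prop;achronal}}
The convergence was shown in the preceding proof. Fix $n$. Inscribe staircases $\ell_N$
in $\ell$, with bounded Lipschitz constants and with $\ell_N\to\ell$ uniformly. We
require them to agree with $\ell$ at the parameter values where $\ell$ passes from one
cell to another. Corresponding parts of $\ell_N$ and $\ell$ then lie in the same cell.
Lemma \ref{lem;gauss} and the continuity just proved give $Z^{\ell_N}\to Z^\ell$ in
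probability on $\{X^{\ell_0,0}\in\Omega_n\}$. By Proposition \ref{prop;global},
$Z^{\ell_N}$ has the law of $X^{\ell_N,0}$, which tends to that of $X^{\ell,0}$. So the
law of $Z^\ell$, restricted to this event, is dominated. Letting $n\to\infty$, we see
that $Z^\ell$ is Brownian.

Take $\ell$ containing $\ell(t)$, with $L$ arbitrarily large. It follows that $S_t\xi$
and $\xi$ have the same law modulo a constant phase. Both laws are invariant under
constant phases, because $S_t(e^{i\theta}\xi)=e^{i\theta}S_t\xi$. Hence they are equal.
\end{prf}

\section{Poincar\'e invariance and decay of correlations}

\subsection{The action of the Poincar\'e group}
The Poincar\'e group is generated by the translations and the boosts
$g_\lam(a,b)=(e^{-\lam}a,e^\lam b)$. It maps rectangles to rectangles and preserves
$da\,db$. It also preserves \eqref{sys}, if $A$ is transformed as a one-form and
$g_\lam$ acts on the spinor by
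\[
(u,v)\mapsto(e^{\lam/2}u,\ e^{-\lam/2}v)\circ g_\lam^{-1}.
\]
Let $D$ be any rectangle, with sides $h_1,h_2$, and let $(F,G)$ be the trace on its
lower boundary. Define
\[
\zeta_D=(h_1^{-1/2}F,\ h_2^{-1/2}G)\in C([0,1];\co^2)\quad\text{modulo rotation}.
\]
This quantity is gauge invariant. If a regular solution is transformed by $g$, the new
$\zeta_{gD}$ equals the old $\zeta_D$, and the same holds for $I_D$.

From now on $\zeta_D$ and $I_D$ denote the limits for $(\psi^\ep,\A^\ep)$. They are
continuous in $D$, since $U,V,I,\theta_1$ and $\varphi$ converge uniformly in each cell.

\begin{prop}\label{prop;poincare}
\begin{enumerate}
\item If $D'\subset D$, then $\zeta_{D'}$ and $I_{D'}$ are measurable functions of
$\zeta_D$. The bounded functions of finitely many $\zeta_D$ are dense in $\cH$.
\item If $a\le a'$ and $b\le b'$ for all $(a,b)\in D$ and $(a',b')\in D'$, then
$\zeta_D$ and $\zeta_{D'}$ are independent.
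\item For each $g$ in the Poincar\'e group, the families $(\zeta_{gD},I_{gD})_D$ and
$(\zeta_D,I_D)_D$ have the same law.
\item The substitution $\zeta_D\mapsto\zeta_{gD}$ defines a strongly continuous unitary
representation $T_g$ on $\cH$, which preserves products and expectations. The
translation by $t$ in time acts by $O\mapsto O\circ S_t$.
\end{enumerate}
\end{prop}

\begin{prf}{Proposition \ref{prop;poincare} and Theorem \ref{thm;inv}}
The lower boundary of $D$ is part of a staircase in a large square. So the traces of
$(\psi^\ep,\A^\ep)$ on it converge, after a rotation, to a Brownian trace. The iterated
integrals of a Brownian trace are measurable functions of its path. Apply Proposition
\ref{prop;global} in $D$, with the lower boundary as $\ell_0$. It expresses
$\zeta_{D'}$ and $I_{D'}$ as functions of $\zeta_D$.

These functions are limits of the corresponding ones for regular solutions. Hence they
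are the same for $(gD',gD)$ as for $(D',D)$. The law of $\zeta_D$ does not depend on $D$.
Since finitely many rectangles are always contained in one, (3) follows.

Take $D=[-L,L]^2$. Modulo one common rotation, the traces on all staircases from the
left corner are functions of $\zeta_D$. By the proof of Proposition
\ref{prop;achronal}, they approximate the trace on the diagonal. So $\zeta_D$
determines $\xi|_{(-L,L)}$ modulo a phase. Letting $L\to\infty$ completes (1).

In (2), the two lower boundaries are non-overlapping parts of one staircase, on which
the trace is Brownian. This gives the independence.

By (1) and (3), $T_g$ is well defined and unitary. It is strongly continuous because
$\zeta_D$ is continuous in $D$. Finally, apply Proposition \ref{prop;global} to the
square $[-L,L]^2$ and to its translate by $t$ in time, each with its diagonal. This is
allowed by Proposition \ref{prop;achronal}. It shows that the translated family
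$(\zeta_D)_D$ is the same function of $S_t\xi$ as the original family is of $\xi$. This
proves (4).

In particular $O\circ S_{t+t'}=O\circ S_t\circ S_{t'}$ for all $O\in\cH$. Together with
Proposition \ref{prop;achronal}, this proves Theorem \ref{thm;inv}.
\end{prf}

\subsection{Decay of correlations}
We write $T_{t,x}$ for the action of the translation by $(t,x)$, and
$T_{g_\lam}=e^{\lam K}$. Then
\begin{equation}\label{conj}
e^{\lam K}T_{t,x}e^{-\lam K}=T_{p(\lam)},\qquad
p(\lam)=(t\cosh\lam+x\sinh\lam,\ x\cosh\lam+t\sinh\lam).
\end{equation}
On the domain of $K$ put $\|O\|_K=\|O\|_{L^2}+\|KO\|_{L^2}$.

\begin{prop}\label{prop;decay}
Let $O_1,O_2$ be in the domain of $K$, and let $O_2$ be a function of $\zeta_D$ with
$D=[-L,L]^2$. Then, for $|t|>|x|$,
\[
|\Cov(O_1,T_{t,x}O_2)|\le5\Big(\frac L{|t|-|x|}\Big)^{1/2}\|O_1\|_K\|O_2\|_K .
\]
\end{prop}

\begin{prf}{Proposition \ref{prop;decay}}
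We may assume $\E\,O_2=0$. Let $O$ be $O_2$ or $KO_2$. It has mean zero. It is a
function of $\zeta_{2D}$, since $g_\lam D\subset2D$ for small $\lam$.

Put $\Delta=|t|-|x|$. The null coordinates of $p(\lam)$ are $e^{-\lam}(x-t)$ and
$e^\lam(x+t)$. For $0\le\lam\le1$ they move in the same direction, each with speed at
least $\Delta/e$. By Proposition \ref{prop;poincare} (2), $T_{p(\lam)}O$ and
$T_{p(\lam')}O$ are orthogonal when $|\lam-\lam'|\ge4eL/\Delta$. Schur's test and
duality then give, for every $O'\in\cH$,
\begin{equation}\label{bessel}
\int_0^1|\langle O',T_{p(\lam)}O\rangle|^2\,d\lam
\le\frac{8eL}\Delta\,\|O'\|_{L^2}^2\|O\|_{L^2}^2 .
\end{equation}
Let $h(\lam)=\langle O_1,T_{p(\lam)}O_2\rangle$. By \eqref{conj},
$h(\lam)=\langle e^{-\lam K}O_1,T_{t,x}e^{-\lam K}O_2\rangle$, so that
\[
h'(\lam)=-\langle KO_1,T_{p(\lam)}O_2\rangle-\langle O_1,T_{p(\lam)}KO_2\rangle .
\]
The claim follows from \eqref{bessel} and
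$|h(0)|\le\|h\|_{L^2(0,1)}+\|h'\|_{L^2(0,1)}$.
\end{prf}

\begin{prf}{Theorem \ref{thm;mix}}
We begin with (2). By Proposition \ref{prop;global}, $\sup_{D'\subset D}|I_{D'}|$
exceeds $Cn^2$ with probability $O(n^{-q})$ for every $q$. So it has all moments. Hence
$\chi\mapsto\langle w,\chi\rangle$ is bounded from $C_c^2(D)$ to every $L^q(\PP)$,
$q<\infty$. By Proposition \ref{prop;poincare},
$T_g\langle w,\chi\rangle=\langle w,\chi\circ g^{-1}\rangle$. It follows that local
fields belong to the domain of $K$, and that $O^{t,x}=T_{t,x}O$. Proposition
\ref{prop;decay} gives the estimate for $|t|-|x|\ge1$. For large $|x|-|t|$ the
covariance vanishes by Proposition \ref{prop;poincare} (2). In the remaining region we
use the Cauchy-Schwarz inequality.

We prove (1) by induction on $k$. The case $k=1$ is Theorem \ref{thm;inv}. Take a
sequence of times $0=t_1<\dots<t_k$ whose gaps tend to infinity. After passing to a
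subsequence, $t_j/t_k\to c_j$, where $c_1=0$ and $c_k=1$. Fix $N>0$. For $0\le y\le N$
apply the boost with $\lam=y/t_k$. Then $t_j\cosh\lam-t_j\to0$ and
$t_j\sinh\lam\to c_jy$. By \eqref{conj} and strong continuity,
\[
\E\prod_jT_{t_j,0}O_j=\E\prod_jT_{t_j,c_jy}O_j+o(1),
\]
uniformly in $y$. After averaging in $y$, the right hand side becomes
$\E(PP_N)+o(1)$, where
\[
P=\prod_{c_j=0}T_{t_j,0}O_j,\qquad
P_N=\frac1N\int_0^N\prod_{c_j>0}T_{t_j,c_jy}O_j\,dy .
\]
Each product involves fewer than $k$ times. Put $e_0=\prod_{c_j=0}\E\,O_j$ and
$e_1=\prod_{c_j>0}\E\,O_j$. The induction hypothesis gives $\E P\to e_0$,
$\E P_N\to e_1$ and
\[
\E|P_N|^2\to\frac1{N^2}\int_0^N\!\!\int_0^N
\prod_{c_j>0}\E\big(\bar O_j\,T_{0,c_j(y-y')}O_j\big)\,dy\,dy' .
\]
Spatial translations are mixing by Proposition \ref{prop;poincare} (1) and (2). So the
last expression tends to $|e_1|^2$ as $N\to\infty$. The limiting variance of $P_N$ is
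thus arbitrarily small, and (1) follows.

For (3), the Cameron-Martin theorem says that the law of $f+\xi$ has a square
integrable density with respect to that of $\xi$. Almost sure statements therefore
carry over. Let $Q_f\in\cH$ be the average of this density over constant phases. Then
\[
\E\,O(S_t(f+\xi))=\E(Q_f\,T_{t,0}O).
\]
This tends to $\E\,O$, by (1) with $k=2$ and approximation in $L^2$.
\end{prf}

\begin{prf}{Corollary \ref{cor;MTM}}
For a smooth solution of \eqref{MTM} put $A=\frac g2(|v|^2\,db-|u|^2\,da)$. The first
two equations of \eqref{sys} hold with $\mu=-im/2$. They imply
$\pt_b|u|^2=\pt_a|v|^2=2\RE(\bar\mu u\bar v)$. So the third equation holds with
$\kappa=2g\bar\mu=img$.

Solve a linear wave equation for the gauge function, so as to impose the Lorenz
condition and $\A(0)=0$. Before this change, $A_1=\frac g2(|v|^2-|u|^2)$. Hence the new
initial spinor is $\mathcal G(u,v)|_{t=0}$, and the gauge invariant state at time $t$
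is $\mathcal G(u,v)(t)$, up to a constant phase. The theorems were proved for all
$\mu$, $\kappa$ and $\nu$, so they apply.
\end{prf}

\noindent
{\bf Remark.} The null structure cannot be dropped from Theorem \ref{thm;gwp}. For the
coupling $\al=I$ of \cite{MO} we have $\pt_tA_1^\ep-\pt_xA_0^\ep=|\psi^\ep|^2$. By local
conservation of charge, the integral of this function over $0\le t\le1$, $|x|\le2$ is
at least $\|\rho_\ep*\xi\|_{L^2(-1,1)}^2$. This tends to infinity almost surely, so
$\A^\ep$ has no limit even as a distribution.

\end{document}
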